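\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cM}{\mathcal M}
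\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\ii}{\mathbf i}
\newcommand{\1}{\mathbf 1}
\newcommand{\vv}{\mathrm v}
\newcommand{\Pf}{P^{\mathrm f}}

\begin{document}

\title[Optimal asymptotic expansions for Haar unitary matrices]{Optimal regularity for the asymptotic expansion in deterministic and Haar unitary matrices, and application to the edge of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a self-adjoint noncommutative polynomial, evaluated in independent Haar unitary matrices and deterministic matrices of size $N$. Parraud showed that the expected normalized trace of $f(P)$ has an expansion in powers of $N^{-2}$, with a remainder of order $N^{-2k-2}$, when $f$ has $4k+7$ derivatives. We show that any regularity above $4k+3$ is enough, and that any regularity above $3k+5/2$ is enough when there is no deterministic matrix. Regularity is measured in $L^1$, and in this scale both thresholds are optimal. The second one confirms, for Haar unitary matrices and coefficients of fixed size, an exponent conjectured by Chen, Garza-Vargas and van Handel. As a corollary, the norm of every polynomial in independent Haar unitary matrices converges at the rate $N^{-2/3+o(1)}$, where the best known rate was $N^{-1/2+o(1)}$. The proof also gives a local law valid for every polynomial and at every energy.
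\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Harer and Zagier \cite{HZ}, the moments of many random matrices have been expanded in powers of the inverse of the dimension. For the unitary group, this can be done with the Weingarten calculus \cite{CS} or with the Schwinger--Dyson equations \cite{GN}. Test functions which are merely smooth are harder to handle. Haagerup and Thorbj\o rnsen \cite{HT12} treated a single GUE matrix. Parraud then treated arbitrary polynomials in GUE and deterministic matrices \cite{ParGUE}, and in Haar unitary and deterministic matrices \cite{Par}. In Theorem 1.1 of \cite{Par}, a remainder of order $N^{-2k-2}$ requires $4k+7$ derivatives. When there is no deterministic matrix, the polynomial method of \cite{CGTV} allowed Chen, Garza-Vargas and van Handel \cite{CGV} to lower this number to $4k+5$, and their result was extended to products of traces in \cite{CN}.

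The number of derivatives matters because it sets the scale at which the expansion sees the spectrum. Polynomials in these matrices have no outliers, by \cite{HT05} in the Gaussian case and \cite{CM} in the unitary case. If each power of $N^{-1}$ costs $\beta$ derivatives, then the expansion rules out eigenvalues at a distance larger than $N^{-1/\beta+o(1)}$ from the limiting spectrum. The general results above all have $\beta=2$, whereas the Tracy--Widom scale $N^{-2/3}$ corresponds to $\beta=3/2$. This scale is suggested in the introduction of \cite{Par} for polynomials without deterministic matrices, and the value $\beta=3/2$ is conjectured in \cite[Section 1.3.2]{CGV}. The rate $N^{-2/3+o(1)}$ was known for special models, such as most quadratic polynomials in Wigner matrices \cite{FKN}.

In this paper we find the regularity threshold, with and without deterministic matrices. Given a polynomial $P$ with matrix coefficients, let $K_0$ be the sum of the norms of its coefficients and set $K=K_0+3$. For $s=m+\vartheta$, with $m\geq0$ an integer and $0<\vartheta\leq1$, and for $f$ continuous, we set
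\[
\norm f_s=\sum_{j=0}^m\int_{-K}^K|f^{(j)}|+\sup_{0<t\leq1}t^{-\vartheta}\int_{-K}^{K-t}\big|f^{(m)}(x+t)-f^{(m)}(x)\big|\,dx ,
\]
where derivatives are taken in the weak sense. This is the $L^1$ version of the H\"older norm $\norm f_{\mathcal C^s}$ on $[-K,K]$, and it is at most a constant times that norm.

\begin{theorem}\label{main}
Fix the following data:
\begin{itemize}
\item independent Haar unitary matrices $U^N=(U_1^N,\dots,U_d^N)$ of size $N$, and a $d$-tuple $u$ of free Haar unitaries, free from $\M_N(\C)$;
\item a tuple $Z^N$ of deterministic matrices of size $N$ and of norm at most $1$;
\item a self-adjoint polynomial $P$ in these variables and their adjoints, with coefficients in $\M_D(\C)$;
\item a number $\varepsilon\in(0,1]$.
\end{itemize}
Write $P^N=P(U^N,Z^N)$ and $\Pf=P(u,Z^N)$, and let $\Sigma$ and $\mu$ be the spectrum and the spectral distribution of $\Pf$. Set
\[
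s_k=4k+3\quad\text{in general},\qquad s_k=3k+\tfrac52\quad\text{if $P$ does not involve $Z^N$}.
\]
There are distributions $\alpha_0=\mu,\alpha_1,\alpha_2,\dots$ supported in $\Sigma$, determined by $P$ and the joint distribution of $Z^N$, and a constant $C$ depending only on $P$ and $\varepsilon$, such that for all $N\geq1$, $k\geq0$ and $f$,
\begin{equation}\label{maineq}
\bigg|\E\Big[\frac1{DN}\Tr_{DN} f(P^N)\Big]-\sum_{i=0}^k\frac{\alpha_i(f)}{N^{2i}}\bigg|\leq\frac{C^{k+1}(k+1)^{6k}}{N^{2k+2}}\norm f_{s_k+\varepsilon}.
\end{equation}
Moreover $|\alpha_{k+1}(f)|\leq C^{k+1}(k+1)^{6k}\norm f_{s_k+\varepsilon}$.
\end{theorem}

Neither threshold can be lowered.

\begin{theorem}\label{sharp}
Let $k\geq0$ and $s>0$. In each of the following cases, the left-hand side of \eqref{maineq} is not $\mathcal O(N^{-2k-2}\norm f_s)$ uniformly over $N$, $Z^N$ and smooth $f$.
\begin{enumerate}
\item $P=\frac12(Z_1+Z_1^*)+Z_2(U_1+U_1^*)Z_2^*$ and $s<4k+3$. Here the bound fails even with $\norm f_{\mathcal C^s}$.
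\item $P=U_1+U_1^*+U_2+U_2^*$ and $s<3k+5/2$. Here the bound with $\norm f_{\mathcal C^s}$ fails for $s<3k+3/2$.
\end{enumerate}
\end{theorem}

Let us comment on the scope of these statements.
\begin{itemize}
\item The coefficients $\alpha_i$ are those of \cite{Par}. Functions of class $\mathcal C^{4k+4}$ are covered in general, and functions of class $\mathcal C^{3k+3}$ are covered without deterministic matrices. The factor $k^{15k}$ of \cite{Par} becomes $k^{6k}$. The condition $\norm{Z_j^N}\leq1$ is only a normalization, since $P$ can be rescaled.
\item We do not track how $C$ depends on $P$, as \cite{Par} does. In particular $C$ depends on $D$, unlike the constants of \cite{CGV}, so we say nothing new about coefficients of growing size.
\item The endpoint $s=s_k$ is left open. In the H\"older scale the threshold is also $4k+3$ in general, but without deterministic matrices we only locate it between $3k+3/2$ and $3k+5/2$.
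\end{itemize}

To reach the thresholds we need an estimate on scales where the expansion has stopped being useful. It is the following local law. Local laws on optimal scales are known for $A+UBU^*$ \cite{BES}, and in the bulk for polynomials in Wigner matrices under stability conditions \cite{EKN}; see also the recent work \cite{GHW}. The version below needs no assumption on $P$ or on $\mu$.

\begin{theorem}\label{local}
In the setting of Theorem \ref{main}, for every $s\in(1,2]$ there is a constant $C$, depending only on $P$ and $s$, such that for all $N$, $f$ and $t\geq0$,
\[
\P\bigg(\Big|\frac1{DN}\Tr_{DN} f(P^N)-\int f\,d\mu\Big|>C\,\frac{\log(2N)+t}{N}\norm f_s\bigg)\leq e^{-t}.
\]
\end{theorem}

Our main application concerns the edges of the spectrum. The previous bounds for arbitrary polynomials, in \cite{Par} and \cite{CGV}, were of order $N^{-1/2+o(1)}$.

\begin{cor}\label{edge}
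Assume that $P$ does not involve $Z^N$. There are $C,c>0$ such that for all $N$ and $\kappa\in(0,1]$,
\begin{equation}\label{edgeeq}
\P\big(\spec(P^N)\not\subset\Sigma+(-\kappa,\kappa)\big)\leq CN\,e^{-cN\kappa^{3/2}}.
\end{equation}
Hence almost surely, for $N$ large enough, all eigenvalues are within $\mathcal O((\log N/N)^{2/3})$ of $\Sigma$. The prefactor $N$ in \eqref{edgeeq} can be removed if $\Sigma$ is a finite union of intervals and $\mu([x-t,x+t])=\mathcal O(t^{3/2})$ at each endpoint $x$. Finally, for every polynomial $Q$ with matrix coefficients, self-adjoint or not, and every $\varepsilon>0$, almost surely for $N$ large enough,
\[
\big|\,\norm{Q(U^N)}-\norm{Q(u)}\,\big|\leq N^{-2/3+\varepsilon}.
\]
\end{cor}

As in \cite{Par}, we write the coefficients as iterated integrals along a semigroup, here the one attached to the Schwinger--Dyson equations (compare \cite{GN}). We apply this formula to the resolvent at distance $\eta$ from $\Sigma$. Each power of $N^{-1}$ then costs $\eta^{-2}$ per unit of time, provided that variances are bounded without any loss. Without deterministic matrices, words of length $\ell$ have been damped by $e^{-t\ell}$ at time $t$. Counting words shows that from then on each power of $N^{-1}$ only costs $t^{-3}$. Stopping at $t=\sqrt\eta$ balances the two costs at $\eta^{-3/2}$.

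Several of our tools come from elsewhere. Lemma \ref{normal} is a form of the operator-valued Ihara--Bass formula of Bordenave and Collins \cite{BC}, and we derive it from finite rank commutators, as in the theory of rational operators \cite{DR}. The count in Lemma \ref{count} is a relative of the count of non-backtracking paths in \cite{FS}. In Proposition \ref{det}, the upper bound uses Zirnbauer's color--flavor transformation \cite{Zir}. The lower bound uses a method of types for Gram matrices, in the spirit of Austin \cite{Aus}. Limits of determinants of random unitary pencils are studied in \cite{JRR}.

Section \ref{framework} fixes the framework. Section \ref{prelim} studies linear pencils and contains the proof of Theorem \ref{local}. Theorem \ref{main} is proved in Section \ref{proofmain}, and Corollary \ref{edge} and Theorem \ref{sharp} in Section \ref{conseq}.

\section*{List of notations}
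\begin{itemize}
\item $C,c$: positive constants which may change from line to line. They depend only on $P$ and on fixed exponents such as $\varepsilon$.
\item $\A$, $\A^0$, $\B$, $F_\ell$, $\K_a$, $\Theta_t$, $\Delta$: Subsection \ref{words}.
\item $\delta_i$, $\D_i$, $\vv(F)$: derivatives and variance, Subsection \ref{deriv}.
\item $|h|_1$: the $L^1$ norm of a polynomial, Subsection \ref{approx}.
\item $\bu$, $\bw$, $m_a$, $T$, $L_t$: objects attached to a pencil, Subsection \ref{pencils}.
\item $Y_N(f)=\Tr_{DN}f(P^N)-DN\int f\,d\mu$.
\item $[F]$, $Q_t$, $\cM_t$, $\cS$, $W_n$: Subsection \ref{first}.
\end{itemize}

\section{Framework and standard properties}\label{framework}

\subsection{Reduced words in a free product}\label{words}
Let $\B=\M_N(\C)$, or $\B=\C$ when there is no deterministic matrix. Let $(\A,\tau)$ be the reduced free product of $\B$ with the $\mathcal C^*$-algebra of $u$, and $\A^0$ the algebraic free product. Maps defined on $\A$, including $\tau$, act entrywise on matrices over $\A$. For such a matrix, $\Tr$ is the sum of the diagonal entries.

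A \emph{letter} is an element $a$ of $\{\pm1,\dots,\pm d\}$, and $u_{-i}=u_i^*$. A \emph{reduced word} of length $\ell$ is a product $b_0u_{a_1}b_1\cdots u_{a_\ell}b_\ell$, where $b_j\in\B$ and $\tau(b_j)=0$ whenever $a_{j+1}=-a_j$. Reduced words span $\A^0$. By freeness, two of them are orthogonal in $L^2(\A,\tau)$ unless they have the same letters, in which case
\begin{equation}\label{inner}
\langle b_0u_{a_1}\cdots b_\ell,\ b_0'u_{a_1}\cdots b'_\ell\rangle=\prod_j\tau(b_jb_j'^*).
\end{equation}
We write $F_\ell$ for the component of length $\ell$ of $F\in L^2(\A,\tau)$. Let $\K_a$ be the closed span of the reduced words with $b_0=1$ and $a_1=a$. Left multiplication by $u_a$ maps $\K_{-a}^\perp$ onto $\K_a$, and raises lengths by one on this space.

For $t\geq0$ we set $\Theta_tF=\sum_\ell e^{-t\ell}F_\ell$. This is the free product of the identity of $\B$ with the Poisson kernels $u_i^n\mapsto e^{-t|n|}u_i^n$. A reduced free product of unital, trace-preserving, completely positive maps is completely positive \cite{BD}, so $\Theta_t$ is a contraction of $\A$.

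The Fuglede--Kadison determinant \cite{FK} of an invertible matrix $L$ over $\A$ is $\Delta(L)=\exp\tau(\Tr\log|L|)$. It is multiplicative, it equals $|\det L|^{1/N}$ for matrices over $\M_N(\C)$, and along a smooth path of invertible matrices $(\log\Delta(L))'=\Re\,\tau(\Tr L^{-1}L')$.

\subsection{Noncommutative derivatives}\label{deriv}
Let $\delta_i:\A^0\to\A^0\otimes\A^0$ be the derivation which vanishes on $\B$ and on $u_j$ for $j\neq i$, and satisfies $\delta_iu_i=u_i\otimes1$ and $\delta_iu_i^*=-1\otimes u_i^*$. We write $\delta_iF=\sum F'\otimes F''$ and $\D_iF=\sum F''F'$. Since $\delta_i$ cuts a reduced word into two reduced words,
\begin{equation}\label{coalg}
\delta_i\Theta_t=(\Theta_t\otimes\Theta_t)\delta_i,\qquad(\tau\otimes\tau)\delta_i=0,\qquad-(\tau\otimes\id)\delta_i=\Pi_i,
\end{equation}
where $\Pi_i$ is the orthogonal projection on $\K_{-i}$. The Leibniz rule then gives
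\begin{equation}\label{commut}
\Pi_i(HF)=(\Pi_iH)F-\sum\tau(HF')F''\qquad\text{for all }H\in L^2(\A,\tau).
\end{equation}
For $F\in\A$, at most one tensor $\sum F'\otimes F''$ in the algebraic tensor product $\A\otimes\A$ satisfies \eqref{commut}. When it exists we call it $\delta_iF$, and we define $\D_iF$ as before. If $L$ is a matrix over $\A^0$ which is invertible over $\A$, then applying \eqref{commut} to the product $(HL^{-1})L$ shows that
\begin{equation}\label{inverse}
\delta_i(L^{-1})=-(L^{-1}\otimes1)(\delta_iL)(1\otimes L^{-1}).
\end{equation}
Finally we set
\[
\vv(F)=\sum_{\ell\geq1}\frac1\ell\sum_{i=1}^d\norm{(\D_iF)_\ell}_2^2 .
\]

\subsection{The random matrix model}\label{model}
For $M=lN$, we evaluate elements of $\A^0$ by sending $u$ to a tuple $U^M$ of independent Haar unitary matrices of size $M$, and $b\in\B$ to $b\otimes I_l$. We use three classical facts.

First, the invariance of the Haar measure gives the Schwinger--Dyson equation: for $F,F_2,\dots,F_k\in\A^0$,
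\begin{equation}\label{SD}
\E\Big[(\Tr_M\otimes\Tr_M)(\delta_iF)\prod_{j}\Tr_MF_j\Big]+\sum_j\E\Big[\Tr_M(F\,\D_iF_j)\prod_{j'\neq j}\Tr_MF_{j'}\Big]=0 .
\end{equation}

Second, consider $k$ monomials containing at most $\ell$ unitary letters in total, and let $M\geq\ell$. By the Weingarten formula \cite{CS}, the expected product of their traces is a sum of at most $(\ell!)^2$ terms. Each term is the product of a power $M^j$ with $0\leq j\leq\ell+k$, of normalized traces of products of the deterministic factors, and of $d$ functions of the form
\[
\frac1{n!}\sum_{\lambda\vdash n}\frac{\chi_\lambda(1)\chi_\lambda(\varsigma)}{\prod_{(x,y)\in\lambda}(M+y-x)},\qquad n\leq\ell,\ \varsigma\in S_n .
\]
These functions have no pole in $|M|\geq\ell$, and their modulus is at most $1$ on $|M|=2\ell$. For $k=1$ the resulting rational function of $M$ is odd, which is why only even powers appear in \cite{Par}.

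Third, by \cite[Theorem 5.17]{Mec}, if a real function $\varphi$ of $U^M$ is $\lambda$-Lipschitz for the Hilbert--Schmidt norm, then
\begin{equation}\label{conc}
\P(\varphi\geq\E\varphi+t)\leq e^{-(M-2)t^2/24\lambda^2}.
\end{equation}

\subsection{Polynomial approximation}\label{approx}
For a polynomial $h$ of degree at most $q$, we set $|h|_1=\int_0^{2\pi}|h(K\cos\theta)|\,d\theta$. For $0<\eta\leq1$, the ellipse $z=K\cos(\theta+\ii\eta)$ stays at distance at least $c\eta$ from $[-K_0,K_0]$, an interval which contains $\Sigma$ and $\spec(P^N)$. On this ellipse,
\begin{equation}\label{ellipse}
\oint|h(z)|\,|dz|\leq Ce^{q\eta}|h|_1 .
\end{equation}
Indeed $\zeta^qh(K(\zeta+\zeta^{-1})/2)$ is a polynomial in $\zeta$, so its $L^1$ means on circles increase with the radius.

\begin{lemma}\label{decomp}
Let $s=m+\vartheta>1$ and $\norm f_s<\infty$. There are polynomials $h_j$ of degree at most $2^{j+1}$, depending linearly on $f$, such that $f=\sum_{j\geq0}h_j$ uniformly on a neighborhood of $[-K_0,K_0]$ and
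\[
|h_j|_1\leq(C(m+1))^{m+1}2^{-js}\norm f_s .
\]
If $f$ is smooth, the series converges in $\mathcal C^\infty([-K,K])$.
\end{lemma}

\begin{proof}
Take a smooth $\chi$, supported in $[-K_0-1,K_0+1]$ and equal to $1$ near $[-K_0,K_0]$, with $|\chi^{(i)}|\leq(C(m+1))^i$ for $i\leq m+1$. Put $\tilde f(\theta)=(\chi f)(K\cos\theta)$. In Fa\`a di Bruno's formula for $\tilde f^{(n)}$, the coefficient of $(\chi f)^{(i)}$ is at most $C^nn^{n-i}$. Thus for $n\leq m+1$,
\[
\|\tilde f^{(n)}\|_{L^1}\leq(C(m+1))^{m+1}\norm f_{W^{n,1}[-K,K-1]}.
\]
Let $V_j$ be the de la Vall\'ee Poussin mean of order $2^j$. The Jackson--Favard inequality \cite[Chapter 7]{DL} gives $\|\tilde f-V_j\tilde f\|_{L^1}\leq C2^{-jn}\|\tilde f^{(n)}\|_{L^1}$. Let $t=2^{-j}$ and $f_1(x)=t^{-1}\int_0^tf(x+y)\,dy$. On $[-K,K-1]$ we have
\[
\norm{f-f_1}_{W^{m,1}}\leq t^\vartheta\norm f_s,\qquad\norm{f_1}_{W^{m+1,1}}\leq t^{\vartheta-1}\norm f_s .
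\]
Using $n=m$ for $f-f_1$ and $n=m+1$ for $f_1$, we get $\|\tilde f-V_j\tilde f\|_{L^1}\leq(C(m+1))^{m+1}2^{-js}\norm f_s$. It remains to define $h_j(K\cos\theta)=(V_j-V_{j-1})\tilde f(\theta)$, with $V_{-1}=0$.
\end{proof}

\section{Preliminary work}\label{prelim}

\subsection{Linear pencils}\label{pencils}

\begin{defi}
A \emph{pencil} of size $\rho$ is a matrix $L=A+B\bu$. Here $A,B\in\M_\rho(\B)$ and $\bu=\sum_iE_iu_i$, where $E_1,\dots,E_d$ are diagonal projections of $\M_\rho(\C)$ with sum $1$. An element of $\A$ is \emph{rational of size $\rho$} if it equals $vL^{-1}v'$, where $L$ is a pencil of size $\rho$ which is invertible over $\A$, and $v$ and $v'$ are a row and a column over $\B$.
\end{defi}

Sums of rational elements are represented by direct sums of pencils. The product of $v_1L_1^{-1}v_1'$ and $v_2L_2^{-1}v_2'$ is represented by
\begin{equation}\label{product}
\begin{pmatrix}L_1&-v_1'v_2\\0&L_2\end{pmatrix}.
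\end{equation}
The elements $b$, $u_i^*$ and $u_i$ are represented by $1$, $u_i$ and $\big(\begin{smallmatrix}1&-u_i\\0&1\end{smallmatrix}\big)$. So every square matrix $H$ of polynomials can be written $vL_0^{-1}v'$, with $v,v'$ rectangular and $L_0$ an upper triangular pencil whose diagonal entries are $1$ or some $u_i$. The pencil
\begin{equation}\label{linearize}
L=\begin{pmatrix}L_0&-v'\\v&0\end{pmatrix}
\end{equation}
has Schur complement $H$. Hence, wherever it is evaluated, $L$ is invertible as soon as $H$ is, $H^{-1}$ is a corner of $L^{-1}$, and $\norm{L^{-1}}\leq C(1+\norm{H^{-1}})$. Moreover $\Delta(L)=\Delta(H)$, and on matrices $\det L=\det H\prod_i(\det U_i)^{k_i}$ with $0\leq k_i\leq\operatorname{rank}E_i$.

To an invertible pencil we attach
\[
R=L^{-1}B\bu=1-L^{-1}A,\qquad m_{-i}=E_i\tau(R)E_i,\qquad m_i=E_i-m_{-i},
\]
as well as $m_\pm=\sum_im_{\pm i}$, $\bw=\sum_am_au_a$ and $\gamma=Am_++Bm_-$.

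\begin{lemma}\label{normal}
The matrices $m_a$ are idempotents and $\gamma$ is invertible. With $T=-\gamma^{-1}(Am_-+Bm_+)$, we have
\begin{equation}\label{factor}
L=\gamma(1-T\bw)(m_++m_-\bu),\qquad m_a\tau(T)m_{-a}=0 .
\end{equation}
For $\xi\in[0,1]$ the matrix $1-\xi T\bw$ is invertible, and the component of length $\ell$ of its inverse is $(\xi T\bw)^\ell$. Finally $\Theta_t(L^{-1})$ is the inverse of the pencil
\[
L_t=A+B(e^tm_-+e^{-t}m_+)\bu ,
\]
which has the same idempotents as $L$.
\end{lemma}

\begin{proof}
By \eqref{inverse} and \eqref{commut} with $H=1$, we have $\Pi_i(E_iL^{-1})=m_{-i}L^{-1}$. Since $\Pi_i$ is a projection, $m_{-i}$ is an idempotent. The entries of $m_{-i}L^{-1}$ lie in $\K_{-i}$, and those of $m_iL^{-1}$ lie in $\K_{-i}^\perp$.

Put $V=(m_++m_-\bu)L^{-1}$. For every letter $a$, the entries of $m_aV$ lie in $\K_{-a}^\perp$, so those of $m_au_aV$ lie in $\K_a$. The equation $LL^{-1}=1$ reads
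\[
\gamma V+(Am_-+Bm_+)\bw V=1 .
\]
Its component of length zero is $\gamma V_0=1$, so $\gamma$ is invertible and $V=\gamma^{-1}+T\bw V$. This gives the factorization, and $V_\ell=(T\bw)^\ell\gamma^{-1}$ by induction. If we multiply the same identity by $m_a$ and project on $\K_{-a}$, we get $m_a\tau(T)m_{-a}u_{-a}V=0$. This completes the proof of \eqref{factor}.

The components of $\Theta_tV$ show that it is the inverse of $\gamma(1-e^{-t}T\bw)$. Since $L^{-1}=(m_++m_-\bw)V$, we have $\Theta_t(L^{-1})=(m_++e^{-t}m_-\bw)\Theta_tV$. This is the inverse of $\gamma(1-e^{-t}T\bw)(m_++e^tm_-\bu)$, which equals $L_t$. The matrix $R$ of $L_t$ is $\Theta_tR$, so the idempotents are unchanged.
\end{proof}

Conjugating $L$ by a scalar matrix which commutes with every $E_i$ conjugates $m_a$, $\gamma$ and $T$ in the same way. We may therefore assume, when convenient, that the $m_a$ are diagonal projections. Each index $j\leq\rho$ then carries a letter $a(j)$.

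\subsection{The variance of a rational element}
The next bound involves the norm of $F$ and not that of its derivative. This is what makes our exponents sharp.

\begin{prop}\label{variance}
If $F$ is rational of size $\rho$, then $\vv(F)\leq\pi\rho^2\norm F^2$, and $\sum_i\norm{(\D_iF)_\ell}_2^2\leq\rho^2\norm F^2$ for every $\ell\geq1$.
\end{prop}

\begin{proof}
For an invertible pencil $L$, put $J_i(L)=\Tr(E_iR)$. By Lemma \ref{normal},
\[
R=(m_++m_-\bw)(1-T\bw)^{-1}(m_--Tm_+)\bu ,
\]
so that for $\ell\geq1$,
\[
J_i(L)_\ell=-\Tr\big(m_i(T\bw)^\ell\big)+\Tr\big(m_{-i}(\bw T)^\ell\big).
\]
Let $L'$ be a second invertible pencil of size $\rho$, and make the idempotents of both pencils diagonal. Let $\Phi$ be the matrix indexed by the pairs $(j,k)$ with $a(j)=a'(k)$, with entries
\[
\Phi_{(j,k),(j_1,k_1)}=\tau\big(T_{jj_1}(T'_{kk_1})^*\big).
\]
We expand the traces as sums over closed paths and use \eqref{inner}. Each cross term contains an entry of $m_i\tau(T)m_{-i}$, or of its analogue for $L'$, and thus vanishes. What remains is
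\begin{equation}\label{powersum}
\sum_i\langle J_i(L)_\ell,J_i(L')_\ell\rangle=\Tr\Phi^\ell .
\end{equation}
The left-hand side tends to $0$ as $\ell\to\infty$. So the eigenvalues of $\Phi$, of which there are at most $\rho^2$, lie in the open unit disc.

Now let $F=vL^{-1}v'$ with $\norm F\leq1$. For $|\lambda|<1$ the pencil $L^\lambda=L-\lambda v'v$ is invertible, because $1-\lambda F$ is. By \eqref{inverse},
\begin{equation}\label{gradient}
\D_iF=-\Tr(E_iL^{-1}v'vR)=-\frac d{d\lambda}\Big|_{\lambda=0}J_i(L^\lambda).
\end{equation}
By \eqref{powersum}, $\sum_i\|J_i(L^\lambda)_\ell\|_2^2\leq\rho^2$, and Cauchy's estimate gives the second claim. Next, the function
\[
\varphi(\lambda,\lambda')=\sum_{\ell\geq1}\frac1\ell\sum_i\big\langle J_i(L^\lambda)_\ell,J_i(L^{\overline{\lambda'}})_\ell\big\rangle
\]
is holomorphic on the bidisc. By \eqref{powersum} it is a sum of at most $\rho^2$ numbers $-\log(1-x)$ with $|x|<1$, so $|\Im\varphi|\leq\pi\rho^2/2$. Its nonconstant Taylor coefficients are therefore at most $\pi\rho^2$ in modulus. The coefficient of $\lambda\lambda'$ is $\vv(F)$.
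\end{proof}

\subsection{Determinants, and proof of Theorem \ref{local}}

\begin{prop}\label{det}
Let $|z|\leq4K$ and $\eta=\min(1,\dist(z,[-K_0,K_0]))>0$. Set
\[
\psi(z)=\log|\det(z-P^N)|-N\log\Delta(z-\Pf).
\]
Then $\E\,e^{|\psi(z)|}\leq(2N/\eta)^C$.
\end{prop}

\begin{proof}
Let $L=A+B\bu$ be the pencil \eqref{linearize} for $H=(z-P)^*(z-P)$, and let $\rho\leq C$ be its size. We have $\norm A,\norm B\leq C$, and $\norm{L^{-1}}\leq C\eta^{-2}$ wherever $L$ is evaluated. Put $\Lambda=2N/\eta$.

\textbf{Step 1: $\E\,e^{2\psi}\leq\Lambda^C$.} Make the $m_a$ diagonal and consider the positive map $\Upsilon(\Xi)=\sum_am_a\tau(T^*\Xi T)m_a$ on $\M_\rho(\C)$. By \eqref{inner}, $\Tr\Upsilon^\ell(1)$ is the sum of the squared $L^2$ norms of the entries of $(T\bw)^\ell$, which is summable in $\ell$ by Lemma \ref{normal}. So $\Xi=\sum_{\ell\geq0}\Upsilon^\ell(1)$ exists and $\Upsilon(\Xi)\leq\Xi$. After conjugating $L$ by $\Xi^{1/2}$, we may assume that
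\begin{equation}\label{column}
m_a\tau(T^*T)m_a\leq m_a\quad\text{for all }a.
\end{equation}
Besides, $\tau((T\bw)^\ell)=0$ for $\ell\geq1$, so $\log\Delta(1-\xi T\bw)$ has zero derivative on $[0,1]$. Hence $\Delta(H)^N=|\det\gamma|$, where $\gamma$ is viewed as a matrix of size $\rho N$.

The map $X\mapsto\det(A+BX)$ is a linear combination of minors of $X$. It is thus a linear function of the operator $\bigwedge X$ induced on the exterior algebra. Let $\rho_i$ be the rank of $E_i$. On $\bigwedge(\C^{\rho_i}\otimes\C^N)$, the operator $\E[(\det U_i)^{-k_i}\bigwedge(1\otimes U_i)]$ is the orthogonal projection on the vectors which transform by $\det^{k_i}$. By skew Howe duality \cite{Howe}, these vectors form the irreducible representation of $\mathrm U(\rho_i)$ with highest weight $(N^{k_i},0^{\rho_i-k_i})$. Its dimension $n_i$ is at most $(N+1)^{\rho_i^2}$ by Weyl's formula.

This representation contains the top exterior power of $\operatorname{ran}\varpi_i\otimes\C^N$, for every orthogonal projection $\varpi_i\leq E_i$ of rank $k_i$. By Schur's lemma, the projection on it is $n_i$ times the average over $\varpi_i$ of the projections on these lines. Let $\varpi=\sum_i\varpi_i$. The tensor product of the projections on the lines is the leading coefficient in $x$ of $\bigwedge(x\varpi\otimes I_N)$. The corresponding coefficient of $\det(A+xB\varpi)$ is $\det(A(1-\varpi)+B\varpi)$. Therefore
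\[
\E\det H=\Big(\prod_in_i\Big)\det\gamma\ \E_\varpi\det S_\varpi,\qquad S_\varpi=(m_+-Tm_-)(1-\varpi)+(m_--Tm_+)\varpi .
\]
Since $\varpi$ commutes with every $E_i$, \eqref{factor} and \eqref{column} give $\Tr\tau(S_\varpi^*S_\varpi)\leq\rho$. The inequality between arithmetic and geometric means yields $|\det S_\varpi|\leq1$. Thus $\E\det H\leq(N+1)^{\rho^2}\Delta(H)^N$.

\textbf{Step 2: $\E\,e^{-4\psi}\leq\Lambda^C$.} We may assume that $N\geq\rho$, since otherwise $|\psi|\leq C\log\Lambda$. We compare the size $N$ with the sizes $M=lN$. Writing $\mathbf U$ for the evaluation of $\bu$ at size $M$, set
\[
\mathcal I_M=\pi^{\rho M}\,\E(\det H)^{-2}=\E\int_{\C^\rho\otimes\C^M}e^{-|A\phi+B\mathbf U\phi|^2}d\phi .
\]
The function $\log\det H$ is $C\eta^{-2}\sqrt M$-Lipschitz. By \eqref{conc} and asymptotic freeness \cite{Voi},
\begin{equation}\label{limit}
\lim_{l\to\infty}\mathcal I_{lN}^{1/l}=\pi^{\rho N}\Delta(H)^{-2N}.
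\end{equation}
It is enough to bound this limit below by $\Lambda^{-C}\mathcal I_N$.

View $\phi$ as a $\rho\times M$ matrix and let $\Gamma(\phi)=\sum_iE_i\phi\phi^*E_i$. The image of the Lebesgue measure by $\Gamma$ has the Wishart density
\[
\vol_M(\Gamma)=\prod_i\frac{\pi^{\rho_iM-\rho_i(\rho_i-1)/2}}{(M-1)!\cdots(M-\rho_i)!}(\det\Gamma_i)^{M-\rho_i},
\]
where the $\Gamma_i$ are the blocks of $\Gamma$. By Stirling's formula,
\begin{equation}\label{stirling}
\log\vol_M(\Gamma)=M\log\det(\pi e\Gamma/M)+\mathcal O\big(\log(M+\norm\Gamma+\|\Gamma^{-1}\|)\big).
\end{equation}
The image of $e^{-|A\phi+B\phi'|^2}d\phi\,d\phi'$ by $(\Gamma(\phi),\Gamma(\phi'))$ has the continuous density
\[
\mathcal J_M(\Gamma,\Gamma')=\vol_M(\Gamma)\vol_M(\Gamma')\,\E\exp\big(-|A\Gamma^{1/2}\phi_0+B\Gamma'^{1/2}\phi_0'|^2\big),
\]
where $\phi_0,\phi_0'$ are independent and uniform on $\{\Gamma(\phi)=1\}$. Given $\phi$, the vector $\mathbf U\phi$ is uniform among those with the same $\Gamma$. Moreover $A$ and $B$ act separately on the $l$ blocks of $\C^{lN}$. These two facts give
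\begin{equation}\label{types}
\mathcal I_M=\int\frac{\mathcal J_M(\Gamma,\Gamma)}{\vol_M(\Gamma)}\,d\Gamma,\qquad\mathcal J_{lN}=\mathcal J_N^{*l}\quad\text{almost everywhere}.
\end{equation}

Given $U^N$, the weight $e^{-|L\phi|^2}$ is proportional to a Gaussian law with covariance between $c$ and $C\eta^{-4}$. With probability at least $1/2$ under this law, $|\phi|^2\leq\Lambda^C$ and each row of $\phi$ is at distance at least $c$ from the span of the others. So at least half of $\mathcal I_N$ comes from the region $\Lambda^{-C}\leq\Gamma\leq\Lambda^C$. This region has volume at most $\Lambda^C$, so it contains a point $\Gamma_0$ with
\[
\mathcal J_N(\Gamma_0,\Gamma_0)\geq\Lambda^{-C}\,\mathcal I_N\vol_N(\Gamma_0).
\]
Near $(\Gamma_0,\Gamma_0)$ the gradient of $\log\mathcal J_N$ is at most $\Lambda^C$. The same lower bound therefore holds on $(\Gamma_0,\Gamma_0)+\mathcal Q$, where $\mathcal Q$ is a centered cube of side $\Lambda^{-C}$. Since $\1_{\mathcal Q}*\1_{\mathcal Q}\geq\Lambda^{-C}\1_{\mathcal Q}$, we get
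\[
\mathcal J_{lN}\geq\big(\Lambda^{-C}\,\mathcal I_N\vol_N(\Gamma_0)\big)^l\quad\text{on }l(\Gamma_0,\Gamma_0)+\mathcal Q .
\]
By \eqref{stirling}, $\vol_{lN}(\Gamma)\leq(\Lambda^C\vol_N(\Gamma_0))^l$ when $(\Gamma,\Gamma)$ lies in this cube and $l$ is large. Inserting both bounds in \eqref{types} gives $\lim_l\mathcal I_{lN}^{1/l}\geq\Lambda^{-C}\mathcal I_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $h$ be a nonzero polynomial of degree at most $q$, with $q\geq1$. The function $\psi$ is harmonic outside $[-K_0,K_0]$, and $Y_N(h)=\frac1{\pi\ii}\oint h\,\partial_z\psi\,dz$. Take the ellipse of \eqref{ellipse} with $\eta=1/q$. On it, $|\partial_z\psi|$ is at most $Cq$ times the mean of $|\psi|$ over a circle of radius $c/q$. Hence $|Y_N(h)|$ is at most $Cq|h|_1$ times an average of $|\psi|$, with deterministic weights, over points at distance at least $c/q$ from $[-K_0,K_0]$. By Jensen's inequality and Proposition \ref{det},
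\begin{equation}\label{localpoly}
\E\exp\Big(\frac{|Y_N(h)|}{Cq|h|_1}\Big)\leq(2qN)^C .
\end{equation}
Lemma \ref{decomp} then gives $|Y_N(f)|\leq C\norm f_s\sum_j\lambda_j\xi_j$, where the $\lambda_j$ are proportional to $2^{-j(s-1)}$ with sum $1$, and $\E e^{\xi_j}\leq(2^{j+2}N)^C$. By H\"older's inequality, $\E\exp(\sum_j\lambda_j\xi_j)\leq(2N)^C$. Markov's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{A first formula for the coefficients}\label{first}
Let $[F]$ be the class of $F\in\A^0$ modulo $\B$ and commutators. Both $\D_iF$ and $\Tr_MF-M\tau(F)$ depend only on $[F]$. Define
\[
\cN[F]=\sum_i\big[(\tau\otimes\id+\id\otimes\tau)\delta_i\D_iF\big].
\]
The space of classes is spanned by the \emph{cyclically reduced} words $w=b_1u_{a_1}\cdots b_\ell u_{a_\ell}$ with $\ell\geq1$, meaning the reduced words for which also $\tau(b_1)=0$ if $a_1=-a_\ell$. For such a word, $\D_iw$ is the sum of the rotations which end with $u_i$, minus the sum of those which begin with $u_i^*$. All these rotations are reduced of length $\ell$, and it follows that $\cN[w]=\ell[w]$. The semigroup $Q_t=e^{-t\cN}$ thus satisfies $\D_iQ_t=\Theta_t\D_i$.

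Let $\F$ be the symmetric algebra over the space of classes, and extend $\cN$ to it as a derivation. For $\Psi=[F_1]\cdots[F_k]$, let $\Psi_j$ and $\Psi_{jj'}$ be the products with the indicated factors removed. We set
\begin{align*}
\mathcal C\Psi&=-\sum_{j\neq j'}\sum_i\tau(\D_iF_j\,\D_iF_{j'})\,\Psi_{jj'},\\
\cS\Psi&=-\sum_j\sum_i\sum\,[(\D_iF_j)']\,[(\D_iF_j)'']\,\Psi_j-\sum_{j\neq j'}\sum_i\,[\D_iF_j\,\D_iF_{j'}]\,\Psi_{jj'} .
\end{align*}
The first part of $\cS$ \emph{splits} a factor and the second one \emph{joins} two factors. All these operators preserve the finite-dimensional space $\F_\ell$ spanned by the products of total length at most $\ell$.

Let $\cM_t=e^{t(\mathcal C-\cN)}$. Differentiating in $t$, one checks that
\begin{equation}\label{mehler}
\cM_t\Psi=\sum_{\mathfrak m}\ \prod_{\{j,j'\}\in\mathfrak m}c_t(F_j,F_{j'})\prod_{j\text{ unmatched}}Q_t[F_j],
\end{equation}
where $\mathfrak m$ runs over the partial matchings of $\{1,\dots,k\}$ and
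\[
c_t(F,H)=-\sum_{\ell\geq1}\frac{1-e^{-2t\ell}}\ell\sum_i\tau\big((\D_iF)_\ell(\D_iH)_\ell\big).
\]
On $\F_\ell$, the operator $\cM_t$ is a polynomial of degree at most $\ell$ in $e^{-t}$. The limit $\cM_\infty$ takes scalar values, so $\cS\cM_\infty=0$.

Let $\cE_M(\Psi)=\E\prod_j(\Tr_MF_j-M\tau(F_j))$, viewed as a rational function of $M$. Apply \eqref{SD} with $F=\D_iF_1$, then sum over $i$ and over the choice of the first factor. This gives $\cE_M(\cN-\mathcal C)=M^{-1}\cE_M\cS$, and hence, for $0\leq t\leq\infty$,
\[
\cE_M=\cE_M\cM_t+\frac1M\int_0^t\cE_M\cS\cM_s\,ds .
\]
The case $t=\infty$ shows that $\cE_M$ has no pole at $M=\infty$. We can thus write
\[
\cE_M=\sum_{n\geq0}M^{-n}W_n,\qquad W_0=\cM_\infty .
\]
On $\F_\ell$ this series converges to the expectation for $M\geq\ell$, by Subsection \ref{model}. Iterating the integral equation, we obtain for $0<t<\infty$
\begin{align}
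W_n&=\int_{[0,\infty)^n}\cM_\infty\cS\cM_{t_{n-1}}\cdots\cS\cM_{t_0},\label{dysoninf}\\
W_n&=\sum_{j=0}^n\int_{t_0+\dots+t_j=t}W_{n-j}\,\cM_{t_j}\cS\cM_{t_{j-1}}\cdots\cS\cM_{t_0}.\label{dyson}
\end{align}
The simplex in \eqref{dyson} has volume $t^j/j!$. For a polynomial $h$, we put
\[
\nu_n(h)=W_n\big([\Tr h(\Pf)]\big),\qquad\alpha_i=\nu_{2i-1}/D\quad(i\geq1).
\]
Recall that $\nu_n=0$ for even $n$.

\subsection{Estimate of the coefficients in the general case}
Let $G(z)=(z-\Pf)^{-1}$ and $g(z)=\Tr G(z)$. In this subsection and the next one, $\eta=\min(1,\dist(z,\Sigma))$ unless an ellipse is specified.

\begin{defi}
A \emph{leaf} is an element $w$ or $wG_{jk}(z)w'$, where $w$ and $w'$ are subwords, possibly empty, of monomials of $P$. \emph{Atoms} are defined by induction, together with a \emph{complexity} and an \emph{age}.
\begin{itemize}
\item A leaf is an atom of complexity $1$ and age $0$.
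\item The product of two atoms of the same age is an atom of that age, and the complexities add.
\item If $F$ is an atom of age $t$, then $\Theta_sF$ is an atom of age $t+s$ with the same complexity.
\end{itemize}
A \emph{loop} of complexity $p$ and age $t$ is a class $Q_s[F]$, where $F$ is an atom of complexity $p$ and age $t-s$. Its cyclic derivatives are the elements $\Theta_s\D_iF$.
\end{defi}

An atom is a holomorphic function on the connected set $(\C\cup\{\infty\})\setminus\Sigma$, and its Taylor coefficients at infinity lie in $\A^0$. We apply the maps of Subsection \ref{first} to these coefficients. Whenever we bound a scalar series obtained in this way, we also claim that it extends holomorphically to the complement of $\Sigma$. Values on $[\Tr h(\Pf)]$ are then recovered from values on $[g(z)]$ by Cauchy's formula.

Let $F$ be an atom of complexity $p$ and age $t$. The following properties hold by induction on its construction.
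\begin{enumerate}
\item[(A1)] $\norm F\leq\eta^{-p}$, since $\Theta_s$ is a contraction.
\item[(A2)] $\delta_iF$ is a linear combination of tensors of two atoms of age $t$, with complexities $p'+p''=p+1$. For each pair $(p',p'')$, the moduli of the coefficients add up to at most $C$.
\item[(A3)] $F=vL^{-1}v'$, where $L$ is a block upper triangular pencil with $p$ diagonal blocks, all equal to $(L^{(z)})_t$. Here $L^{(z)}$ is a fixed invertible pencil of size $r\leq C$ which represents all the leaves.
\end{enumerate}
For (A2) we use \eqref{inverse} on leaves, the Leibniz rule and \eqref{coalg}; the pair $(p',p'')$ records which leaf is differentiated. The resulting tensor satisfies \eqref{commut} at the level of Taylor coefficients, hence for every $z\notin\Sigma$. For (A3) we use \eqref{product} and Lemma \ref{normal}. Note that if $L$ is block upper triangular, then so are $m_a$, $T$ and $L_s$, and their diagonal blocks are the ones attached to the diagonal blocks of $L$.

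By (A1), (A3) and Proposition \ref{variance}, every loop $F$ of complexity $p$ satisfies
\begin{equation}\label{loopvar}
\vv(F)\leq Cp^2\eta^{-2p},\qquad\sup_{i,\ell}\norm{(\D_iF)_\ell}_2\leq Cp\,\eta^{-p}.
\end{equation}

\begin{lemma}\label{mass}
Let $C_*$ be a large enough constant. For $n\geq1$, put $\bar n=2n+1$ and $y_p=(C_*/\eta)^p\sqrt{\bar n/p}$. For $0\leq j\leq n$,
\[
\cM_{t_j}\cS\cM_{t_{j-1}}\cdots\cS\cM_{t_0}[g(z)]=\sum_\iota c_\iota(z)\Psi_\iota ,
\]
where the sum is finite and the $c_\iota$ are holomorphic outside $\Sigma$. Each $\Psi_\iota$ is a product of loops of age $t_0+\dots+t_j$ and of total complexity at most $2j+1$. Moreover, with $p(F)$ the complexity of $F$,
\[
\sum_\iota|c_\iota(z)|\prod_{F\text{ in }\Psi_\iota}y_{p(F)}\leq C\sqrt n\,\eta^{-1}\,(Cn^2\eta^{-2})^j .
\]
The value $t_j=\infty$ is allowed, and then every $\Psi_\iota$ equals $1$.
\end{lemma}

\begin{proof}
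Give a loop $F$ of complexity $p$ the weight $(y_p^2+\bar n\,\vv(F))^{1/2}$. By \eqref{loopvar}, this weight lies between $y_p$ and $\sqrt2\,y_p$ if $C_*$ is large. Weights are multiplied over the factors of a product, and added over the terms of a linear combination with the moduli of the coefficients. The weight of $[g(z)]$ is at most $C\sqrt n/\eta$. We follow it through each operator.

Consider a product of loops $F_1\cdots F_k$ of total complexity at most $\bar n$. Let $x_j$ be the weight of $Q_tF_j$, and let $d_j=\vv(F_j)-\vv(Q_tF_j)$. By the Cauchy--Schwarz inequality, $|c_t(F_j,F_{j'})|\leq\sqrt{d_jd_{j'}}$. With $\xi$ a standard real Gaussian variable, the weight of \eqref{mehler} is therefore at most
\[
\E\prod_j\big(x_j+\sqrt{d_j}\,\xi\big)\leq\prod_j\big\|x_j+\sqrt{d_j}\,\xi\big\|_{L^{\bar n}}\leq\prod_j(x_j^2+\bar nd_j)^{1/2}.
\]
Here we used H\"older's inequality and Gaussian hypercontractivity. The right-hand side is the weight of $F_1\cdots F_k$, so $\cM_t$ does not increase weights.

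By (A2), a cyclic derivative of a loop of complexity $p$ is a combination of atoms of complexity $p+1$, with coefficients of total modulus at most $Cp$. Splitting this loop thus produces a weight of at most
\[
Cp\sum_{p'+p''=p+2}y_{p'}y_{p''}\leq Cp\,\bar n\,(C_*/\eta)^{p+2}\leq C\eta^{-2}p\,\bar n\,y_p .
\]
Joining two loops produces a weight of at most $Cpp'y_{p+p'+2}\leq C\eta^{-2}pp'\,y_py_{p'}$. Summing over loops and pairs of loops, we see that $\cS$ multiplies weights by at most $C\bar n^2\eta^{-2}$. It increases the total complexity by $2$.
\end{proof}

\begin{prop}\label{general}
For $n,q\geq1$ and every polynomial $h$ of degree at most $q$,
\[
|\nu_n(h)|\leq q\big(Cq^2\log(2q)\big)^n|h|_1 .
\]
Moreover $\nu_n$ extends to a distribution supported in $\Sigma$.
\end{prop}

\begin{proof}
The element $\Tr h(\Pf)$ is a combination of monomials of degree at most $\ell=Cq$, with coefficients of total modulus at most $C^q|h|_1$. Cauchy's estimate on $|M|=2\ell$, together with Subsection \ref{model}, gives $|\nu_n(h)|\leq(Cq)^{n+C_1q}|h|_1$ for some constant $C_1\geq1$. This settles the case $n\geq C_1q$.

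Let $n\leq C_1q$, and let $\varphi$ be the integrand of \eqref{dysoninf} applied to $[\Tr h(\Pf)]$. We use Lemma \ref{mass} with $j=n$ and $t_n=\infty$, on the ellipse \eqref{ellipse} with $\eta=n/(C_1q)$. It gives
\[
\sup|\varphi|\leq q(Cq^2)^n|h|_1 .
\]
Now $\varphi$ is a polynomial of degree at most $\ell$ in each variable $\xi_j=e^{-t_j}\in[0,1]$, and it vanishes when $\xi_j=0$. Markov's inequality for derivatives of polynomials, applied to one variable at a time, yields
\[
|\varphi|\leq\sup|\varphi|\prod_j\min(1,2\ell^2\xi_j).
\]
Integrating against $\prod_jd\xi_j/\xi_j$, we get $\int|\varphi|\leq(1+\log(2\ell^2))^n\sup|\varphi|$, which proves the bound.

For the support, fix $n$ and let $\nu_n^t$ be defined by restricting \eqref{dysoninf} to $[0,t]^n$. For $q\geq n$, the bound above holds for $\nu_n^t$, uniformly in $t$. Expanding in Chebyshev polynomials, we see that $\nu_n$ and $\nu_n^t$ extend to $\mathcal C^\infty([-K,K])$, and that $\nu_n^t\to\nu_n$ pointwise as $t\to\infty$. By Lemma \ref{mass}, on entire functions $\nu_n^t$ is a contour integral against a function which is holomorphic outside $\Sigma$. Let $f$ be smooth, compactly supported and zero near $\Sigma$. Its convolutions with narrow Gaussian densities are entire. They converge to $f$ in $\mathcal C^\infty([-K,K])$, and to $0$ uniformly on a complex neighborhood of $\Sigma$. Hence $\nu_n^t(f)=0$, and $\nu_n(f)=0$.
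\end{proof}

\subsection{Estimate of the coefficients without deterministic matrices}
Here $\B=\C$, and words are elements of the free group. We view a combination of words of length $\ell$ as a tensor in $(\C^{2d})^{\otimes\ell}$. Given a partition of the positions into intervals $I_1,\dots,I_j$, its \emph{projective norm} is the infimum of $\sum\prod_i\norm{x_i}_2$ over its decompositions $\sum x_1\otimes\cdots\otimes x_j$, where $x_i$ is a function of the letters in $I_i$.

\begin{lemma}\label{cut}
Let $F$ be a loop of complexity $p$ and age $t\in(0,1]$. Then $F=\sum_{\ell\geq1}[f_\ell]$, where $f_\ell$ is a combination of cyclically reduced words of length $\ell$, holomorphic in $z$. For any partition into $j$ intervals, the projective norm of $f_\ell$ is at most $C^j(C/\eta)^p\phi(\ell)$, where
\begin{equation}\label{profile}
\sum_\ell\ell\,\phi(\ell)^2\leq1,\qquad0\leq\phi(\ell)\leq\ell^{-1}e^{-t\ell/4}.
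\end{equation}
\end{lemma}

\begin{proof}
Let $\epsilon_i$ multiply a word by $1$ if it ends with $u_i$, and by $-1$ otherwise. For a cyclically reduced word $w$ of length $\ell$, the element $\sum_i\epsilon_i\D_iw$ is a sum of $\ell$ rotations of $w$. So we can take $f_\ell=\ell^{-1}\sum_i\epsilon_i(\D_iF)_\ell$. The signs $\epsilon_i$ do not change projective norms. Fix $i$ and let $X=\D_iF$. In view of \eqref{loopvar}, it suffices to prove the following two claims.
\begin{enumerate}
\item[(a)] The projective norm of $X_\ell$ is at most $C^{p+j}\norm{X_\ell}_2$.
\item[(b)] $\norm{X_\ell}_2\leq C^pe^{-t\ell/4}\sup_{\ell'}\norm{X_{\ell'}}_2$.
\end{enumerate}
By (A3), \eqref{gradient} and \eqref{product}, $X$ is a linear combination of the entries of the inverse of a block upper triangular pencil with $2p$ diagonal blocks $(L^{(z)})_t$. Let $T$ and $m_a$ be attached to this pencil. By Lemma \ref{normal}, there is a linear form $\lambda$ such that, for all $\ell\geq1$,
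\begin{equation}\label{automaton}
X_\ell(a_1,\dots,a_\ell)=\lambda\big(m_{a_1}\cdot Tm_{a_2}\cdots Tm_{a_\ell}\big).
\end{equation}
By \eqref{factor}, the right-hand side vanishes on words which are not reduced.

\emph{Proof of (a).} For $1\leq s\leq j$, consider the product of the factors of \eqref{automaton} with positions in $I_s\cup\dots\cup I_j$. Let $V^s_b$ be the span of its entries in the block rows $b,b+1,\dots,2p$, viewed as functions of the letters. These spaces decrease with $b$, and $X_\ell\in V_1^1$.

Take $x\in V_b^s$ and project its part beyond $I_s$ on $V^{s+1}_{b'}\ominus V^{s+1}_{b'+1}$, for each $b'\geq b$. The projections add up to $x$. By triangularity, the left tensorands of the $b'$-th projection can be taken in the span of the entries of the product over $I_s$ whose block row and block column both lie in $[b,b']$. This span has dimension at most $r^2(b'-b+1)^2$. Expanding in an orthonormal basis $(e)$ of it, we write the projection as $\sum_ee\otimes x_e$, with
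\[
x_e\in V_{b'}^{s+1},\qquad\sum_e\norm{x_e}_2\leq r(b'-b+1)\norm x_2\leq r2^{b'-b}\norm x_2 .
\]
We iterate from $s=1$ to $s=j-1$. There are at most $2^{2p+j}$ nondecreasing sequences of block indices, and each contributes at most $r^j2^{2p}\norm{X_\ell}_2$.

\emph{Proof of (b).} By \eqref{automaton}, $x_\ell=\norm{X_\ell}_2^2$ is a linear function of $\Phi^{\ell-1}$, where $\Phi=\sum_aTm_a\otimes\overline{Tm_a}$. Order the blocks of $\Phi$ by the sum of their two block indices. Then $\Phi$ is block upper triangular with fewer than $4p$ diagonal blocks. Each of them is a direct sum of copies of the analogous matrix $\Phi_0$ for $(L^{(z)})_t$, which has size $r^2$. By \eqref{powersum},
\[
\Tr\Phi_0^\ell=e^{-2t\ell}\sum_i\|J_i(L^{(z)})_\ell\|_2^2 ,
\]
so $\Phi_0$ has spectral radius at most $e^{-2t}$.

Let $l=\lceil1/t\rceil$. The matrix $\Phi^l$ is annihilated by a polynomial of degree $n_0=4pr^2$ whose roots $\zeta$ satisfy $|\zeta|\leq e^{-2}$. For $1\leq\ell_0\leq l$, the series
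\[
\prod_\zeta(1-\zeta\xi)\sum_{n\geq0}x_{\ell_0+nl}\,\xi^n
\]
is therefore a polynomial of degree less than $n_0$, with coefficients at most $2^{n_0}\sup_\ell x_\ell$. Dividing by the product and applying Cauchy's estimate on $|\xi|=e$, we get $x_{\ell_0+nl}\leq C^pe^{-n}\sup_\ell x_\ell$. Since $1/l\geq t/2$, this proves (b).
\end{proof}

Next we describe $W_n$ on words. Fix lengths $\ell_1,\dots,\ell_k$. A function of $k$ words of these lengths is called \emph{$j$-elementary} if their positions can be partitioned into at most $j$ intervals, each inside one word, in such a way that its pairing with any $\bigotimes_Ix_I$ has modulus at most $\prod_I\norm{x_I}_2$. Such a function is bounded by $1$, and the property is preserved when the partition is refined.

Let $\chi_l$ be the indicator function of $\{1,\dots,l\}$, with $\chi_0=0$. Given a constant $C_0$, we define numbers $\Omega_n(\ell_1,\dots,\ell_k)$ and extend them multilinearly to functions of the lengths. We start from $\Omega_{-1}=0$ and $\Omega_n(\varnothing)=\1_{n=0}$, and we set
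\begin{align}\label{recursion}
\Omega_n(\ell_1,\dots,\ell_k)={}&C_0\sum_{\ell'+\ell''=\ell_1}\Omega_{n-1}(\chi_{\ell'},\chi_{\ell''},\dots)\\
&+C_0\sum_{j=2}^k\ell_j\Big(\sum_{b=0}^{\min(\ell_1,\ell_j)}\Omega_{n-1}(\chi_{\ell_1+\ell_j-2b},\dots)+\1_{\ell_1=\ell_j}\Omega_n(\dots)\Big).\nonumber
\end{align}
The dots stand for the lengths which are not involved.

\begin{lemma}\label{kernel}
If $C_0$ is large enough in terms of $d$, the following holds. On cyclically reduced words of lengths $\ell_1,\dots,\ell_k$, the function $W_n([w_1]\cdots[w_k])$ agrees with a sum of at most $\Omega_n(\ell_1,\dots,\ell_k)$ functions which are $C_0(2n+k)$-elementary.
\end{lemma}

\begin{proof}
Let $u_a$ be the last letter of $w_1$. Apply \eqref{SD} with $F=w_1$ and $i=|a|$, after replacing $U_i$ by $U_i^*$ if $a<0$. The last letter contributes $M\Tr_Mw_1$, and no other cut has an empty side. Comparing the coefficients of the powers of $M$, we obtain, for $\Psi=[w_1]\cdots[w_k]$,
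\begin{align}\label{root}
W_n(\Psi)={}&\sum_{w_1=ww'}\epsilon(w,w')\,W_{n-1}([w][w']\Psi_1)\\
&+\sum_{j=2}^k\sum_{w}\epsilon(w,w)\Big(W_{n-1}([w_1w]\Psi_{1j})+\1_{w_1w=1}W_n(\Psi_{1j})\Big).\nonumber
\end{align}
In the first line $w$ and $w'$ are nonempty. In the second line $w$ runs over the $\ell_j$ rotations of $w_j$. The sign is
\[
\epsilon(w,w')=\1_{w'\text{ begins with }u_{-a}}-\1_{w\text{ ends with }u_a}.
\]

We argue by induction on $2n+k$, after putting the new words in cyclically reduced form. In a split, we fix the position of the cut and the lengths of the two cyclic reductions. In a join, we fix $j$, the rotation, the number $b$ of pairs of letters which cancel between $w_1$ and $w$, and the length of the cyclic reduction of the result. In the last term, we fix $j$ and the rotation. These are the choices counted in \eqref{recursion}.

In each case, the prescribed cancellations occur if and only if two conditions hold. A bounded number of pairs of intervals must carry mutually inverse words, and a bounded number of letters must stop the cancellations. We fix these letters and those which determine $\epsilon$, which leaves at most $C_0$ possibilities.

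Now insert an elementary function given by the induction hypothesis. Pull its partition back to the original positions, cutting it at the boundedly many places where the words were rearranged, and add the cancelled intervals. This adds at most $C_0$ intervals. By the Cauchy--Schwarz inequality, the indicator that two intervals carry mutually inverse words is a bilinear form of norm at most $1$. Fixing a letter only restricts one of the $x_I$. So the resulting function is elementary for the new partition.
\end{proof}

\begin{lemma}\label{count}
Let $\sigma\in(0,1]$ and $\bar n\geq1$. Let $\phi_j\geq0$ be supported in $[1,l_j]$, with $\sum_{j\leq k}l_j\leq\bar n/\sigma$. Assume that $n+k\leq\bar n$ or that $\sigma=1$. Then
\[
\Omega_n(\phi_1,\dots,\phi_k)\leq(C_2\bar n\sigma^{-3})^n\prod_jy(\phi_j),
\]
where $C_2$ depends only on $C_0$, and
\[
y(\phi)=\sqrt{2C_0\bar n}\,\Big(\Big(\sum_\ell\ell\phi(\ell)^2\Big)^{1/2}+\sum_\ell\phi(\ell)\,\omega(\sigma\ell)\Big),\qquad\omega(x)=\frac{e^x\sqrt x}{1+x}.
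\]
\end{lemma}

\begin{proof}
The assumptions pass to the terms of \eqref{recursion}, and they imply $k\leq\bar n$. We use induction on $2n+k$. The function $\omega(x)e^{-x/2}$ is nondecreasing and $x\leq C\omega(x)$, so
\[
y(\chi_l)\leq C\sqrt{\bar n}\,\sigma^{-1}\omega(\sigma l).
\]
Let $x=\sigma\ell$ and $x'=\sigma\ell'$ be at most $\bar n$. We have $\omega(x)\leq e^x\min(1,x^{-1/2})$ and $e^x\min(x,1)\leq C\sqrt{\bar n}\,\omega(x)$. Also $\omega(x+x')\leq\sqrt2\,e^x\omega(x')$ if $x\leq x'$. These inequalities give
\begin{align*}
\sum_{l+l'=\ell}\omega(\sigma l)\omega(\sigma l')&\leq C\sigma^{-1}e^x\min(x,1)\leq C\sigma^{-1}\sqrt{\bar n}\,\omega(x),\\
\sum_{b=0}^{\min(\ell,\ell')}\omega(x+x'-2\sigma b)&\leq C\sigma^{-1}\min(x,x',1)\,\omega(x+x')\leq C\sigma^{-1}\sqrt{\bar n}\,\omega(x)\omega(x').
\end{align*}
Multiply \eqref{recursion} by $\prod_j\phi_j(\ell_j)$, sum over the lengths, and use the induction hypothesis. We measure each contribution as a fraction of the claimed bound. The splits contribute at most $C/C_2$. The joins contribute at most $C\sigma^{-2}\sum_jl_j/(C_2\bar n\sigma^{-3})\leq C/C_2$. For the remaining terms, the Cauchy--Schwarz inequality gives
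\[
C_0\sum_\ell\ell\,\phi_1(\ell)\phi_j(\ell)\leq\frac{y(\phi_1)y(\phi_j)}{2\bar n},
\]
so together they contribute at most $1/2$. The induction closes if $C_2$ is large.
\end{proof}

\begin{prop}\label{scalar}
Assume that $P$ does not involve $Z^N$. For $n\geq1$ and $z\notin\Sigma$,
\begin{equation}\label{resolvent}
|W_n([g(z)])|\leq(Cn)^n\,\eta^{-3n/2-1}.
\end{equation}
For $q\geq1$ and every polynomial $h$ of degree at most $q$,
\begin{equation}\label{scalarpoly}
|\nu_n(h)|\leq\frac qn\Big(\frac{Cq^{3/2}}{\sqrt n}\Big)^n|h|_1\quad\text{if }n\leq q,\qquad|\nu_n(h)|\leq(Cq)^n|h|_1\quad\text{if }n\geq q.
\end{equation}
\end{prop}

\begin{proof}
Fix $t\in(0,1]$ and $n'\leq n$. Let $\Psi$ be a product of $k\leq2n+1$ loops of age $t$ and complexities $p_1,\dots,p_k$. By Lemmas \ref{cut} and \ref{kernel},
\[
|W_{n'}(\Psi)|\leq C^{n'}\,\Omega_{n'}(\phi_1,\dots,\phi_k)\prod_j(C/\eta)^{p_j},
\]
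where each $\phi_j$ satisfies \eqref{profile}. Let $\sigma=t/12$, and for $b\geq1$ let $\phi_j^b$ be the restriction of $\phi_j$ to $b-1<\sigma\ell\leq b$. From \eqref{profile} we get $y(\phi_j^b)\leq C\sqrt{\bar n}\,e^{-2b}$; the first part of \eqref{profile} is needed only for $b=1$.

Apply Lemma \ref{count} to $(\phi_1^{b_1},\dots,\phi_k^{b_k})$ with $\bar n=3n+1+\sum_jb_j$. Since $n'+k/2\leq3n+1$,
\[
\bar n^{\,n'+k/2}\leq(3n+1)^{n'+k/2}e^{\sum_jb_j}.
\]
The sum over the $b_j$ thus converges, locally uniformly in $z$. So $W_{n'}(\Psi)$ is holomorphic outside $\Sigma$, and
\[
|W_{n'}(\Psi)|\leq(Cnt^{-3})^{n'}\prod_j\sqrt n\,(C/\eta)^{p_j}.
\]
The constants here do not depend on the constant $C_*$ of Lemma \ref{mass}. We choose $C_*$ so large that the last product is at most $\prod_jy_{p_j}$. Then \eqref{dyson} and Lemma \ref{mass} give
\[
|W_n([g(z)])|\leq\frac{C\sqrt n}\eta\sum_{j=0}^n\frac{(Cn^2t\eta^{-2})^j}{j!}\,(Cnt^{-3})^{n-j}.
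\]
This holds for all $t$ and $z$. Taking $t=\sqrt\eta$ and using $\sum_jn^j/j!\leq e^n$ proves \eqref{resolvent}.

The first part of \eqref{scalarpoly} follows by integrating over the ellipse \eqref{ellipse} with $\eta=n/q$. For the second part, Lemmas \ref{kernel} and \ref{count} with $\sigma=1$ and $\bar n=\ell$ give $|W_n([w])|\leq C^\ell(C\ell)^n$ for every word $w$ of length at most $\ell$. Hence $|\nu_n(h)|\leq C^q(Cq)^n|h|_1$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $h$ have degree at most $q$. Set $x=Cq^2\log(2q)/N$ in general, and $x=Cq^{3/2}/N$ if $P$ does not involve $Z^N$. By Propositions \ref{general} and \ref{scalar}, $N^{-n}|\nu_n(h)|\leq qx^n|h|_1$ for all $n$. We claim that
\begin{equation}\label{remainder}
\Big|\E\,Y_N(h)-\sum_{n\leq2k}\frac{\nu_n(h)}{N^n}\Big|\leq Cq\log(2q)\,(2x)^{2k+1}|h|_1 .
\end{equation}
If $x\leq1/2$, then $N$ exceeds the degree of $h(P)$. The full series then converges to $\E\,Y_N(h)$, and we sum its tail. If $x>1/2$, then $N\leq Cq^3$, so \eqref{localpoly} gives $|\E\,Y_N(h)|\leq Cq\log(2q)|h|_1$. In this case we also have $\sum_{n\leq2k}x^n\leq2(2x)^{2k+1}$. This proves \eqref{remainder}.

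After division by $DN$, we see that the left-hand side of \eqref{maineq} for $h$ is at most
\[
C^{k+1}N^{-2k-2}\,q^{s_k}\log^{2k+2}(2q)\,|h|_1 .
\]
The same quantity bounds $N^{-2k-2}|\alpha_{k+1}(h)|$. We apply this to the polynomials $h_j$ of Lemma \ref{decomp} with $s=s_k+\varepsilon$, for which $m+1\leq4k+4$. Since
\[
\sum_j2^{-j\varepsilon}(j+2)^{2k+2}\leq(C(k+1))^{2k+3},
\]
both estimates of the theorem follow, with $\alpha_i(f)=\sum_j\alpha_i(h_j)$.

For smooth $f$, this sum is the value at $f$ of the distribution of Proposition \ref{general}. It is continuous for $\norm\cdot_{s_k+\varepsilon/2}$, so for general $f$ it is the limit of the values at mollifications of $f$. In particular it depends only on the restriction of $f$ to a neighborhood of $\Sigma$. Finally, the Weingarten formula shows that $\alpha_i$ depends on $Z^N$ only through its joint distribution. \qed

\section{Consequences and optimality}\label{conseq}

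\subsection{Proof of Corollary \ref{edge}}
Let $b=\lceil C_3/\kappa\rceil$, $j=\lfloor c_1N\kappa^{3/2}\rfloor$ and $q=jb$. We first choose $C_3$ large and then $c_1$ small. We may assume that $j\geq1$. Given $x_0=K\cos\theta_0\in[-K_0,K_0]$ with $\dist(x_0,\Sigma)\geq\kappa$, define a polynomial of degree at most $q$ by
\[
h(K\cos\theta)=\sum_\pm\bigg(\frac{\sin(b(\theta\pm\theta_0)/2)}{b\sin((\theta\pm\theta_0)/2)}\bigg)^{2j}.
\]
We have $0\leq h\leq2$ on $[-K,K]$, $h(x_0)\geq1$ and $|h|_1\leq C/b$. By Bernstein's inequality, $h\geq1/2$ within distance $c/q$ of $x_0$.

The set $\mathcal R=\Sigma+[-1/b,1/b]+\ii[-1/b,1/b]$ is a finite union of rectangles, each at least as wide as it is high. For $z=K\cos\theta\in\mathcal R$, we have $|\Im\theta|\leq C/b$ and $|\sin((\theta\pm\theta_0)/2)|\geq c|z-x_0|$. Hence on $\mathcal R$,
\begin{equation}\label{small}
|h(z)|\leq2\Big(\frac C{b|z-x_0|}\Big)^{2j}\leq e^{-j}\frac{\kappa^2}{|z-x_0|^2}.
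\end{equation}
For $n\leq j$, we integrate \eqref{resolvent} over $\partial\mathcal R$ and get $|\nu_n(h)|\leq Ce^{-j}(Cjb^{3/2})^n$. For $n>j$, \eqref{scalarpoly} gives $|\nu_n(h)|\leq C(Cjb^{3/2})^n$. If $c_1$ is small, then $Cjb^{3/2}\leq N/e$ and $N$ exceeds the degree of $h(P)$. Summing the series, we obtain $|\E\,Y_N(h)|\leq Ce^{-j}$. Together with \eqref{small}, this gives
\begin{equation}\label{onepoint}
\P\big(\dist(x_0,\spec(P^N))\leq c/q\big)\leq2\,\E\Tr_{DN}h(P^N)\leq Ce^{-j}\Big(1+N\int\frac{\kappa^2\,d\mu(x)}{(x-x_0)^2}\Big).
\end{equation}
Sum this over a maximal $c/q$-separated set of admissible points $x_0$. There are at most $Cq\leq CN$ of them, and $\sum_{x_0}\kappa^2(x-x_0)^{-2}\leq Cq\kappa\leq Cj$ for $x\in\Sigma$. The total is at most $CNje^{-j}$, which proves \eqref{edgeeq}. The almost sure statement follows from the Borel--Cantelli lemma.

Under the additional assumption on $\mu$, consider only the points with $\kappa\leq\dist(x_0,\Sigma)\leq2\kappa$. A $c/q$-separated set of them has at most $Cj$ elements, and for each of them the integral in \eqref{onepoint} is at most $C\kappa^{3/2}$. So this region contains an eigenvalue with probability at most $Cj^2e^{-j}$. We sum over the scales $2^l\kappa\leq1$, and use \eqref{edgeeq} with $\kappa=1$ for larger distances. The result is $Ce^{-cN\kappa^{3/2}}$.

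For the last claim, take $P=\big(\begin{smallmatrix}0&Q\\Q^*&0\end{smallmatrix}\big)$, so that $x_+=\max\Sigma=\norm{Q(u)}$. The upper bound on $\norm{Q(U^N)}$ follows from \eqref{edgeeq}. For the lower bound, let $\kappa=\frac12N^{-2/3+\varepsilon}$ with $\varepsilon$ small. Let $h$ be the Chebyshev polynomial of the interval $[-K,x_+-\kappa]$, of degree $q=\lceil\kappa^{-1/2}\log^2N\rceil$. Then $h(x_+)\geq\frac12e^{c\log^2N}$. Haagerup's inequality \cite{Haa} states that $\norm F\leq(\ell+1)\norm F_2$ when $F$ is a combination of reduced words of length $\ell$. It implies
\[
h(x_+)^2=\|h(\Pf)\|^2\leq Cq^3\int h^2d\mu\leq Cq^3\big(1+h(x_+)^2\mu([x_+-\kappa,x_+])\big).
\]
Thus $\mu([x_+-\kappa,x_+])\geq cq^{-3}=N^{-1+3\varepsilon/2-o(1)}$. Let $f\geq0$ be equal to $1$ on $[x_+-\kappa,x_+]$ and supported in $[x_+-2\kappa,x_++\kappa]$, with $\norm f_{1+\varepsilon}\leq C\kappa^{-\varepsilon}$. By Theorem \ref{local} with $t=2\log N$, almost surely $\Tr_{DN}f(P^N)>0$ for large $N$. Hence $\norm{Q(U^N)}\geq x_+-2\kappa$. \qed

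\subsection{Proof of Theorem \ref{sharp}}

\textbf{Part 1.} Suppose that the bound holds with $\norm f_{\mathcal C^s}$ for some $s<4k+3$. For an integer $J\to\infty$, let $\lambda=2\pi J\lceil J^\delta\rceil$. We take $\delta>0$ so small that $\lambda^{s-4k-2}=o(J)$. For $1\leq m\leq k+2$, set
\[
N=m\lfloor\lambda^2\rfloor,\qquad Z_1=\operatorname{diag}(1/J,2/J,\dots,1,0,\dots,0)\otimes I_m,\qquad f(x)=e^{\ii\lambda x}-1,
\]
and let $Z_2$ be the projection on the range of $Z_1$. The distribution of $(Z_1,Z_2)$ does not depend on $m$, so neither do the $\alpha_i(f)$. By assumption, $(mJ)^{-1}\E\Tr_Nf(P^N)$ is then a polynomial of degree at most $k$ in $m^{-2}$, up to an error $o(1)$.

Let us compute its limit. The first $mJ$ columns of $U_1^N$ have the law of $X(X^*X)^{-1/2}$, where $X$ is an $N\times mJ$ standard complex Gaussian matrix. In probability, the top square block of $X/\sqrt N$ and the matrix $X^*X/N-1$ both have norm $\mathcal O(\sqrt{J/N})$. So on the range of $Z_2$, the matrix $P^N$ equals $Z_1+\sqrt t\,H$ up to an error $\mathcal O(J/N)=o(1/\lambda)$ in probability. Here $t=2/N$ and $H$ is a GUE matrix with entries of variance $1$. The error does not affect the limit. The formula of Br\'ezin and Hikami \cite{BH} reads
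\[
\E\Tr_{mJ}e^{\ii\lambda(Z_1+\sqrt tH)}=\frac{e^{-t\lambda^2/2}}{\ii t\lambda}\oint e^{\ii\lambda z}\prod_{j=1}^J\Big(1+\frac{\ii t\lambda}{z-j/J}\Big)^m\frac{dz}{2\pi\ii},
\]
where the contour surrounds all the poles. On the circle $z=j/J+\zeta/(\ii\lambda)$, $|\zeta|=1$, the factors of index other than $j$ have product $1+\mathcal O(J\log J/\lambda)=1+o(1)$. Moreover $e^{\ii\lambda j/J}=1$ and $t\lambda^2\to2/m$. Therefore
\[
\frac1{mJ}\E\Tr_Nf(P^N)\longrightarrow r_me^{-1/m}-1,\qquad r_m=-\frac12\operatorname*{Res}_{\zeta=0}\ e^\zeta\Big(1-\frac2{m\zeta}\Big)^m .
\]
The $r_m$ are rational and $r_1=1$. The divided difference of order $k+1$ of these limits, in the variable $m^{-2}$, has to vanish. This is a nontrivial rational linear relation between the numbers $e^{-1/m}$, which contradicts the transcendence of $e$.

\textbf{Part 2.} Here $\Sigma=[-2\sqrt3,2\sqrt3]$. For $z=\zeta^{-1}+3\zeta$ with $0<\zeta<3^{-1/2}$, the resolvent is $g(z)=\frac\zeta{1-\zeta^2}\sum_w\zeta^{|w|}w$, the sum being over the free group. For $j\geq1$, a nontrivial cyclically reduced word $w$ has $2\cdot3^{j-1}$ reduced conjugates $xwx^{-1}$ with $|x|=j$. Hence
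\[
W_1([g(z)])=\frac\zeta{1-3\zeta^2}\sum_{\ell\geq1}S_\ell\,\zeta^\ell ,
\]
where $S_\ell$ is the sum of $W_1([w])$ over the cyclically reduced words of length $\ell$.

Applying \eqref{root} twice, we see that $S_\ell$ is a signed count of cyclically reduced words $xyx^{-1}x'y'x'^{-1}$ of length $\ell$. Here $y$ is cyclically reduced and $y'$ is one of the $|y|$ rotations of $y^{-1}$. The sign is $+1$ whenever $x'$ is nonempty. For given lengths of $x$, $x'$ and $y$ there are at most $C|y|3^{\ell/2}$ terms, and at least $c|y|3^{\ell/2}$ if $|x|,|x'|\geq3$. So $S_\ell=0$ for odd $\ell$, while for even $\ell$,
\[
(c\ell^3-C\ell^2)3^{\ell/2}\leq S_\ell\leq C\ell^33^{\ell/2}.
\]
Let $z=2\sqrt3+\kappa$ with $\kappa$ small. Then $1-3\zeta^2$ is of order $\sqrt\kappa$, and $W_1([g(z)])\geq c\kappa^{-5/2}$.

Let $\varphi$ be smooth, equal to $1/(1-x)$ for $x\leq1/2$ and to $0$ for $x\geq3/4$. Put $f(x)=\kappa^{-1}\varphi((x-2\sqrt3)/\kappa)$. This function equals $1/(z-x)$ near $\Sigma$, so $\alpha_1(f)=W_1([g(z)])\geq c\kappa^{-5/2}$. For $s>1$, both $\norm f_s$ and $\norm f_{\mathcal C^{s-1}}$ are $\mathcal O(\kappa^{-s})$. It thus suffices to rule out a remainder $\mathcal O(N^{-2k-2}\kappa^{-s})$ with $1<s<3k+5/2$.

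If $k=0$, letting $N\to\infty$ would give $|\alpha_1(f)|\leq C\kappa^{-s}$, which is false. If $k\geq1$, we write the expansion at the sizes $N,2N,\dots,kN$ and solve the resulting Vandermonde system for $N^{-2}\alpha_1(f)$. Bounding $\E\,Y_{jN}(f)$ by Theorem \ref{local}, we obtain for every small $\varepsilon>0$
\[
c\kappa^{-5/2}\leq|\alpha_1(f)|\leq C\big(N\log(2N)\,\kappa^{-1-\varepsilon}+N^{-2k}\kappa^{-s}\big).
\]
Take $N=\lceil\kappa^{-3/2+2\varepsilon}\rceil$ with $4k\varepsilon<3k+5/2-s$. The right-hand side is then $o(\kappa^{-5/2})$ as $\kappa\to0$, a contradiction. \qed

\end{document}
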